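\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\pp}{\mathbb P}
\newcommand{\aaa}{\mathbb A}
\newcommand{\gm}{\mathbb G_m}
\newcommand{\laz}{\mathbb L}
\newcommand{\smk}{\mathbf{Sm}_k}
\newcommand{\cell}{\mathbf{Cell}}
\newcommand{\proj}{\mathbf{Proj}}
\newcommand{\hk}{\mathcal H(k)}
\newcommand{\cat}{\mathcal C}
\newcommand{\mot}{\mathbf M}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\CH}{\mathrm{CH}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
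\newtheorem{remark}[theorem]{Remark}

\title{Operations from Algebraic Cobordism to non-oriented theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over any field of characteristic zero, we classify the operations and poly-operations, additive or not, from a theory obtained from algebraic cobordism by change of coefficients to an arbitrary contravariant functor on the $\aaa^1$-homotopy category. The target needs no orientation, no localization property and no addition. Such operations correspond bijectively to transformations on finite complexes built by attaching cells $\aaa^m$ along $\aaa^m\setminus 0$. This extends the classification of A.~Vishik, which treats oriented targets by means of products of projective spaces; without an orientation these products are insufficient. The main ingredient is an unstable cell decomposition of the spaces representing $\Omega^n$, $n\geq1$. As an application, we show that topological operations lift uniquely to Grothendieck--Witt groups over $\cc$ and to $\mathbf I$-cohomology over $\rr$.
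\end{abstract}

\tableofcontents

\section{Introduction}

In topology, unstable operations on a cohomology theory are studied through the spaces which represent it. For complex cobordism these spaces are unusually simple: W.~S.~Wilson \cite{Wi} proved that those of even degree have only even-dimensional cells. T.~Kashiwabara \cite{Ka} showed that, for suitable complex oriented targets, operations can be read off from products of projective spaces.

In algebraic geometry the corresponding classification is due to A.~Vishik, first for additive operations \cite{SU} and then in general \cite[Theorem 5.1]{Vi}. The source is any theory obtained by change of coefficients from the algebraic cobordism $\Omega^*$ of Levine--Morel \cite{LM}, for example Chow groups or $K_0$. The target is any oriented theory with a right exact localization sequence. An operation is then the same as a transformation on products of projective spaces.

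The orientation of the target enters throughout Vishik's proof. It rules out Chow--Witt groups, Witt cohomology, hermitian K-theory and stable cohomotopy, as well as every target without an addition. The statement itself fails for non-oriented targets, since Pontryagin classes are invisible on products of projective spaces (Example \ref{pontr}). When the source is $K_0$, one can use Grassmannians instead, as J.~Riou did \cite{Ri}. We know of no earlier result of this kind for Chow groups or for cobordism.

In this article we let the target be \emph{any} contravariant functor from the $\aaa^1$-homotopy category to sets. The test objects are the \emph{pure complexes}, obtained by attaching finitely many cells $\aaa^m$ along $\aaa^m\setminus0$. Theorem \ref{MAIN} says that operations on smooth varieties are in bijection with transformations on pure complexes. In particular, every Chow class and every cobordism class on a smooth variety is pulled back from a pure complex.

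It follows that two targets which agree on pure complexes receive the same operations, however much they differ on general varieties. This gives a way to construct operations. Every operation with values in $KO^{2q}(X(\cc))$ lifts uniquely to the Grothendieck--Witt group $GW^q(X)$, and every operation with values in $H^q(X(\rr);\zz)$ lifts uniquely to $H^q(X,\mathbf I^q)$ (Theorem \ref{lift}). For targets represented by $\MGL$-modules, in all bidegrees, one comes back to products of projective spaces (Theorem \ref{large}).

The heart of the proof is Theorem \ref{CELLS}: for $n\geq1$, the motivic space $W_n$ representing $\Omega^n$ is built from cells of the above kind, finitely many in each dimension. This is an algebraic form of Wilson's theorem. On the level of motives it is predicted by the Wilson space hypothesis of M.~Hopkins, see \cite{HH} and \cite[Conjecture 1.6]{BEH}. We obtain the motive of $W_n$ as an intermediate step, using Vishik's theorem. Motives do not see non-oriented theories, so we also have to control the real points of $W_n$, and then pass from these two invariants to the unstable homotopy type.

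Several ideas come from elsewhere. We start from the geometric model of $W_n$ given by Garkusha--Neshitov \cite{GN}. The lifting and gluing conditions we check for it are those of A.~Mathew's criterion in \cite[Appendix A]{EHK}. A theorem of Koll\'ar--Voisin \cite{KV} supplies enough morphisms of varieties into this model. Combining the motive with the real realization is the method of T.~Bachmann \cite{Ba2} for compact spectra, and the return from spectra to spaces rests on his stabilization theorem \cite{Ba3}.

Pure complexes are homotopy types. We do not know whether smooth cellular varieties alone would suffice as test objects, and we do not treat positive characteristic.

Section \ref{sec2} introduces the source theories and the test objects. Section \ref{sec3} presents $W_n$ as a colimit of smooth varieties, and Section \ref{sec4} studies its motive and its real points. The main theorem is stated and proved in Section \ref{sec5}. Section \ref{sec6} contains applications.

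\section{Free theories and pure complexes}\label{sec2}

The field $k$ has characteristic zero, $\smk$ is the category of smooth quasi-projective $k$-varieties, and $\hk$ is the unpointed $\aaa^1$-homotopy category, with morphism sets $[-,-]$. Fibres, cofibres and colimits of spaces are taken in the $\infty$-category of motivic spaces. Put
$$W_n=\Omega^\infty_{\pp^1}\Sigma^{2n,n}\MGL,\qquad \Omega^n(T)=[T,W_n].$$
On $\smk$ this is the theory of Levine--Morel, by \cite{Le1}. We use the following facts from \cite{LM}. The ring $\Omega^*(k)$ is the Lazard ring $\laz$, placed in degrees $\leq0$ and spanned by smooth projective varieties. Restriction to an open subvariety is surjective. We have $\Omega^*\otimes_\laz\zz=\CH^*$. A class in $\Omega^n(X)$ vanishes off a closed subset of codimension $\geq n$, and off one of codimension $\geq n+1$ if its image in $\CH^n(X)$ is zero.

\subsection{Pure complexes}

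\begin{definition}
To \emph{attach an $m$-cell} to a motivic space $K$, where $m\geq0$, is to form the pushout of $K\leftarrow\aaa^m\setminus0\to\aaa^m$ along some map of motivic spaces. A \emph{pure complex} is a space obtained from $\emptyset$ by attaching finitely many cells. Let $\cell\subset\hk$ be the full subcategory of pure complexes, and let $\cat\subset\hk$ be the full subcategory of pure complexes and smooth varieties.
\end{definition}

Projective spaces are pure complexes. So is a product of pure complexes, because $\aaa^{a+b}\setminus 0$ is the union of $(\aaa^a\setminus0)\times\aaa^b$ and $\aaa^a\times(\aaa^b\setminus0)$. All objects of $\cat$ are compact. Since $\MGL^{2a+1,a}(k)=0$ for all $a$, the attaching maps of a pure complex $K$ vanish after smashing with $\MGL$. Thus
\begin{equation}\label{split}
\MGL\wedge K_+\simeq\bigoplus_m\ \bigoplus_{m\text{-cells}}\Sigma^{2m,m}\MGL ,
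\end{equation}
and $\Omega^*(K)$ is a free $\laz$-module with one generator of degree $m$ for each $m$-cell.

For a set $M$, regarded as a disjoint union of points, write $\underline M=[-,M]$ for the functor of locally constant functions. Put $\overline\Omega{}^*=\laz\cdot\Omega^{>0}$. On $\cat$ we have $\Omega^*=\underline\laz\oplus\overline\Omega{}^*$, by \cite{LM} for varieties and by (\ref{split}) for complexes.

\subsection{Operations and poly-operations}

\begin{definition}
A \emph{free theory} is a functor $\Omega^*\otimes_\laz M$ for an $\laz$-module $M$, or a homogeneous component of it when $M$ is graded, or a finite product of such functors. Let $B$ be a contravariant functor from $\hk$ to sets. An \emph{operation} $A\to B$ from a free theory is a family of maps $A(X)\to B(X)$, $X\in\smk$, commuting with pull-backs along morphisms of varieties.
\end{definition}

As products are allowed in the source, poly-operations are included. Let $\proj$ be the category of the ind-varieties $(\pp^\infty)^{\times l}$, $l\geq0$, with morphisms generated by permutations of factors and by partial diagonals, projections, point embeddings and Segre embeddings.

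\begin{theorem}[{Vishik \cite[Theorem 5.1]{Vi}}]\label{vishik}
Let $A^*=\Omega^*\otimes_\laz A$ for a graded $\laz$-algebra $A$. Let $B^*$ be an oriented cohomology theory in the sense of \cite{LM} with the right exact localization sequence of \cite[Definition 2.1]{Vi}. Then restriction is a bijection from natural transformations of set-valued functors $A^*\to B^*$ on $\smk$ to those on $\proj$.
\end{theorem}

In \cite{Vi} transformations preserve $0$. The general case follows by subtracting the value at $0$.

\begin{example}\label{pontr}
Let $k=\rr$. The first Pontryagin class of the bundle of real points is an operation $K_0(X)\to H^4(X(\rr);\qq)$. It vanishes on virtual sums of line bundles, hence on all products of projective spaces. It is non-zero on a large Grassmannian of planes. So Theorem \ref{vishik} fails for non-oriented targets.
\end{example}

Call a functor \emph{elementary} if it has the form $\underline M\oplus\bigoplus_{i\in I}\Omega^{n_i}$, with $M$ an abelian group and all $n_i\geq1$.

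\begin{proposition}\label{pres}
On $\cat$, every free theory is the cokernel of an additive transformation between elementary functors.
\end{proposition}

\begin{proof}
For $T\in\cat$, the $\laz$-module $\overline\Omega{}^*(T)$ has a presentation with generators and relations in positive degrees. For varieties this follows from \cite[Theorem 4.3]{Vi2}, and for complexes from (\ref{split}). Let $N$ be the quotient of the $\laz$-module $\laz\otimes_\zz\Omega^{>0}(T)$ by the relations $1\otimes ax=a\otimes x$, for homogeneous $a,x$ such that $x$ and $ax$ have positive degree. The map $N\to\overline\Omega{}^*(T)$ is bijective in positive degrees, so the presentation gives it a section. The section is onto, as $N$ is generated in positive degrees. Hence $N=\overline\Omega{}^*(T)$.

It follows that $\Omega^*\otimes_\laz M$ is the quotient of $\underline M\oplus\bigoplus_{m\geq1,\,\mu\in M}\Omega^m\cdot[\mu]$ by the elements
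$$x[\mu+\mu']-x[\mu]-x[\mu'],\qquad (ax)[\mu]-x[a\mu]\qquad(x\in\Omega^m,\ m+\deg a\geq1).$$
For fixed $m,a,\mu,\mu'$, each expression is an additive transformation defined on $\Omega^m$. For a homogeneous component, use homogeneous $\mu,\mu'$ and keep the terms of the required degree. Finite products are immediate.
\end{proof}

\section{Approximation by smooth varieties}\label{sec3}

In Sections \ref{sec3} and \ref{sec4} the base field is $\qq$ and $n\geq1$.

\subsection{Finite classes}

Let $X$ be a smooth affine variety. Consider a morphism $f:Y\to X$ of smooth varieties, a vector bundle $V$ on $Y$ of rank $\dim Y-\dim X+n$ (on each component), and a section $s$ whose zero locus $Z$ is finite over $X$. Pulling back the Thom class along $s$ gives a class on $Y$ with support in $Z$. Its push-forward with supports (see \cite{Le2}) is a class $[Y,V,s]\in\Omega^n(X)$. We call such classes \emph{finite}. Disjoint unions show that sums of finite classes are finite. Excision and multiplicativity of Thom classes give the following rules.
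\begin{itemize}
\item[$(a_i)$] $[Y,V,s]$ does not change if $Y$ is replaced by an \'etale neighbourhood of $Z$.
\item[$(a_{ii})$] If $s'$ is a transversal section of $V'$ with zero locus $Y'$, then $[Y,V'\oplus V,(s',s)]=[Y',V|_{Y'},s|_{Y'}]$.
\item[$(a_{iii})$] If $f$ is projective, then $[Y,V,s]=f_*c_{top}(V)$.
\end{itemize}

\begin{proposition}\label{diff}
Every element of $\Omega^n(X)$ is a difference of two finite classes.
\end{proposition}

\begin{proof}
We may assume that $X$ is connected, of dimension $d$. Choose a smooth projective compactification $\overline X$. Consider the span in $\Omega^*(\overline X)$ of the classes
$$u=f_*\big(c_1(L_1)\cdots c_1(L_m)\big),$$
where $Y$ is smooth, projective and connected, $f:Y\to\overline X$ is flat, and the $L_i$ are line bundles. This span is a graded $\laz$-submodule, since $Y$ can be multiplied by any smooth projective variety. By \cite[Theorem 1.6]{KV} it maps onto $\CH^*(\overline X)$. As $\Omega^{>d}(\overline X)=0$, descending induction on the degree shows that it is all of $\Omega^*(\overline X)$; compare \cite{Hu}. So it suffices to treat $u|_X$, with $m=e+n$ and $e$ the relative dimension of $f$.

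Let $H$ be very ample on $Y$, and let $u(t)$, $t\in\zz$, be obtained from $u$ by replacing each $L_i$ with $L_i\otimes H^t$. For $t\gg0$ the sections of $L_i\otimes H^t$ separate any $d+1$ geometric points. Those vanishing on a given subvariety of positive dimension then form a subspace of codimension $>d=\dim\overline X$. Hence, for any closed $Y'\subset Y$, a general section vanishes on no positive-dimensional component of any geometric fibre of $Y'\to\overline X$. Choosing sections one after another, we reach after $e$ steps a zero locus finite over $\overline X$. By $(a_{iii})$, $u(t)|_X$ is a finite class for $t\gg0$.

Chern classes are nilpotent, and the coefficients of the formal multiple $[t](y)\in\laz[[y]]$ are numerical polynomials in $t$. So some iterated finite difference of $t\mapsto u(t)$ vanishes identically. Thus $u=u(0)$ is an integral linear combination of values $u(t)$ with $t\gg0$.
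\end{proof}

\subsection{A tower of varieties}

For an affine $\qq$-scheme $S$ of finite type, consider pairs $(Z,\phi)$ of the following kind. The closed subset $Z\subset\aaa^N_S$ is finite over $S$. The morphism $\phi$ goes from the henselization of $\aaa^N_S$ along $Z$ to the total space of the tautological bundle of rank $N+n$ on a Grassmannian, and the preimage of the zero section is the set $Z$. Let $\Theta_n(S)$ be the colimit of the sets of such pairs as $N$ and the Grassmannian grow.

For smooth $S$, Voevodsky's lemma (see \cite[Section 2]{GN}) identifies $\Theta_n(S)$ with the colimit over $N$ of the sets of maps of pointed sheaves $S_+\wedge(\pp^1)^{\wedge N}\to\MGL_{N+n}$. By \cite[Theorem 1.1]{GN}, applied to $\MGL$,
\begin{equation}\label{GN}
\text{the resulting map }\Theta_n\to W_n\text{ is a motivic equivalence for }n\geq1.
\end{equation}
On an \'etale neighbourhood $U$ of $Z$, the map $\phi$ gives a bundle $V$ with a section $s$. The class of $(Z,\phi)$ in $\Omega^n(S)$ is $[U,V,s]$, because push-forward along $(\pp^1)^N\times S\to S$ inverts the suspension isomorphism.

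\begin{lemma}\label{theta}
\begin{itemize}
\item[$(1)$] For smooth affine $X$, the image of $\Theta_n(X)\to\Omega^n(X)$ is the set of finite classes.
\item[$(2)$] If $S$ is the scheme-theoretic union of closed subschemes $S_1$ and $S_2$, then $\Theta_n(S)=\Theta_n(S_1)\times_{\Theta_n(S_1\cap S_2)}\Theta_n(S_2)$.
\item[$(3)$] Every element of $\Theta_n(S)$ is pulled back from a smooth affine variety.
\end{itemize}
\end{lemma}

\begin{proof}
We use Elkik's theorem \cite{El}: for an affine henselian pair, a morphism from the closed subscheme to a smooth affine variety extends to the whole scheme. By Jouanolou's trick the same holds for smooth quasi-projective targets.

(1) Start with $(Y,V,s)$. Let $J\to Y$ be a torsor under a vector bundle $T$, with $J$ affine. It has a section over the affine scheme $Z$. The difference with this section is a section of $T$ on $J|_Z$; extend it to $J$. Its zero scheme is affine, is \'etale over $Y$ along $Z$, and has fibre $Z$ over $Z$. By $(a_i)$ we may therefore assume that $Y$ is affine.

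Embed $Y$ as a closed $X$-subscheme of $\aaa^N_X$, with normal bundle $\mathcal N$. On a small affine \'etale neighbourhood $U$ of $Y$ there are a retraction $p:U\to Y$ and a transversal section $\nu$ of $p^*\mathcal N$ with zero locus $Y$. The section is obtained by lifting the isomorphism $\mathcal N^\vee\cong I_Y/I_Y^2$. By $(a_{ii})$,
$$[Y,V,s]=[U,p^*(\mathcal N\oplus V),(\nu,p^*s)].$$
The last bundle has rank $N+n$ and is induced from a Grassmannian, as $U$ is affine. This gives the required pair.

(2) The closed subsets glue. Henselization is flat and commutes with passage to closed subschemes. So the henselization along the glued subset is the pushout, along closed embeddings, of the two given henselizations. Hence the morphisms glue uniquely.

(3) Embed $S$ in $\aaa^M$. By Elkik's theorem, $\phi$ extends to an affine \'etale neighbourhood $U$ of $Z$ in $\aaa^{N+M}$. Let $Z'\subset U$ be the preimage of the zero section. After shrinking $U$, the part of $Z'$ over $S$ is the set $Z$. Let $S^h$ be the henselization of $\aaa^M$ along $S$. Zariski's main theorem and the lifting of idempotents give
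$$Z'\times_{\aaa^M}S^h=Z_1\sqcup Z_2,$$
where $Z_1$ is finite over $S^h$ and $Z_2$ has no points over $S$. The map $Z_1\to\aaa^N_{S^h}$ is a closed embedding over $S$, hence a closed embedding by Nakayama's lemma. Together with the extension of $\phi$, it defines a pair over $S^h$ restricting to $(Z,\phi)$. This pair descends to an affine \'etale neighbourhood of $S$ in $\aaa^M$.
\end{proof}

\begin{proposition}\label{tower}
There is a sequence $Y_1\to Y_2\to\cdots$ of morphisms of smooth affine varieties with $\colim Y_j\simeq W_n$. Moreover, if $\iota_j\in\Omega^n(Y_j)$ are the corresponding classes, then the finite classes on a smooth affine $X$ are exactly the pull-backs of the $\iota_j$ along morphisms of varieties $X\to Y_j$.
\end{proposition}

\begin{proof}
Let $\Delta^\bullet$ be the algebraic simplices. For a simplicial subset $Q$ of a standard simplex, let $|Q|$ be the corresponding reduced union of faces of an algebraic simplex. By Lemma \ref{theta}(2), $\Theta_n(X\times|Q|)$ is the set of simplicial maps $Q\to\Theta_n(X\times\Delta^\bullet)$. The same is true with a variety in place of $\Theta_n$.

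We construct the $Y_j$ with compatible elements $y_j\in\Theta_n(Y_j)$, starting from a point. A \emph{problem} at stage $j$ consists of a smooth affine $X$, a pair $Q'\subset Q$, a morphism $u:X\times|Q'|\to Y_j$ and an element $v\in\Theta_n(X\times|Q|)$ extending $u^*y_j$. To solve it, choose a closed embedding $e:X\times|Q'|\to\aaa^M$, and glue $X\times|Q|$ to $Y_j\times\aaa^M$ along $(u,e)$. The result is affine of finite type. By Lemma \ref{theta}(2),(3), the elements $v$ and $y_j$ glue, and the glued element is pulled back from some $(Y_{j+1},y_{j+1})$. Let the transition map be the restriction to $Y_j\times0$. Now $v$ lifts to $Y_{j+1}$. On $X\times|Q'|$ the lift is connected to $u$ by the homotopy $(u,te)$, whose image in $\Theta_n$ is constant.

There are countably many problems at each stage, and each can be carried to any later stage. So we can arrange that all of them are eventually solved. Taking for $Q'\subset Q$ the iterated subdivisions of a simplex and its boundary, we see by simplicial approximation that
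$$\colim_j Y_j(X\times\Delta^\bullet)\to\Theta_n(X\times\Delta^\bullet)$$
is a weak equivalence for every smooth affine $X$. The first claim follows from (\ref{GN}). The second follows from Lemma \ref{theta}(1) and the problems with $Q'=\emptyset$ and $Q$ a point.
\end{proof}

\section{Motives and real points}\label{sec4}

\subsection{Stable invariants}

For a motivic spectrum $E$, let $\pi_i(E)_j$ be the Nisnevich sheaf associated with $X\mapsto[\Sigma^iX_+,E\wedge\gm^{\wedge j}]$. We call $E$ \emph{$c$-connective} if these sheaves vanish for $i<c$. Each $\pi_i(E)_*$ is a homotopy module. In particular, it is a module over Milnor--Witt K-theory $K^{MW}_*$, it has transfers, and it vanishes if it vanishes on all finitely generated fields. We use the elements $\eta$, $\rho=[-1]$ and $h=2+\eta\rho$ of $K^{MW}_*$, for which $\eta h=0$. For a space $C$, the symbol $\pi_i(C)_{-j}$ denotes the $j$-fold contraction of its $\aaa^1$-homotopy sheaf \cite{Mo}.

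A spectrum is \emph{effective} if it lies in the localizing subcategory generated by the $X_+$, with $X$ smooth. A pointed space is \emph{$2$-effective} if its $S^1$-suspension spectrum lies in the localizing subcategory generated by the $X_+\wedge\gm^{\wedge2}$. We identify motives with $H\zz$-modules, and write $\mot$ for the motive and $\widetilde\mot$ for the reduced motive. We need four known results.

\begin{itemize}
\item[$(b_i)$] (Morel \cite{Mo}.) If $E$ is $c$-connective, then so is $H\zz\wedge E$, and $\pi_c(H\zz\wedge E)_*=\pi_c(E)_*/\eta$.

\item[$(b_{ii})$] (Bachmann \cite{Ba1}.) Real realization $E\mapsto E(\rr)$ identifies $SH(\qq)[\rho^{-1}]$ with the classical stable homotopy category. Thus $\pi_i(E(\rr))$ is the colimit of the groups $\pi_i(E)_j(\qq)$ along $\rho$, and $\eta\rho$ realizes to $-2$. If $E(\rr)$ is $c$-connective, so is $E[\rho^{-1}]$.

\item[$(b_{iii})$] (Levine \cite[Section 5]{Le3}.) Let $E$ be effective and $c$-connective, $\pi=\pi_c(E)_*$, and $j\geq1$. For a field $F$, the group $\pi_j(F)$ is generated by the transfers of the subgroups $K_j^{MW}(F')\cdot\pi_0(F')$, for $F'/F$ finite.

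\item[$(b_{iv})$] (Bachmann \cite{Ba3}.) Let $C$ be a $2$-effective $(m-1)$-connected space, $m\geq2$. Then $\pi_m(C)_{-2}\to\pi_m(\Sigma^\infty C)_{-2}$ is an isomorphism. If this sheaf vanishes, then $C$ is $m$-connected.
\end{itemize}

To obtain $(b_{iv})$ in this form, pass to $S^1$-spectra by Morel's suspension theorem. On the localizing subcategory generated by the $X_+\wedge\gm^{\wedge2}$, the $t$-structure generated by these objects is detected by the sheaves $\pi_i(-)_{-2}$ \cite[Section 6]{BY}. In characteristic zero, $\gm$-stabilization induces an equivalence on the corresponding hearts \cite[Theorem 1.1 and Section 4]{Ba3}.

By $(b_{ii})$, the ring spectrum $H\zz(\rr)$ is connective, with $\pi_0=\colim_\rho K_j^M(\qq)=\zz/2$. Real realization followed by extension of scalars therefore gives a colimit-preserving functor from motives to complexes of $\zz/2$-vector spaces, with
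\begin{equation}\label{mod2}
\mot(T)\mapsto C_*(T(\rr);\zz/2),\qquad \zz(m)[2m]\mapsto\zz/2[m].
\end{equation}

\subsection{The invariants of $W_n$}

We use the following standard observation about spaces, or about motives. Suppose that every map from a compact object to $W$ factors through a member of a class $\mathcal T$ of compact objects. Then $W$ is a filtered colimit of members of $\mathcal T$. Indeed, these are cofinal in the filtered $\infty$-category of compact objects over $W$.

\begin{proposition}\label{motive}
The motive $\mot(W_n)$ is a direct sum of motives $\zz(m)[2m]$, $m\geq0$, with finitely many summands for each $m$.
\end{proposition}

\begin{proof}
Each $\iota_j$ extends to a smooth compactification of $Y_j$. So $W_n$ is a filtered colimit of smooth projective varieties $\overline Y$. For a connected smooth $X$, put
$$D^a(X)=\Hom\big(\mot(X),\mot(W_n)(a)[2a]\big)=\colim\CH_{\dim X-a}(X\times\overline Y).$$
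The transition maps are given by correspondences. Hence the square-zero extension $B=\CH^*\oplus D^*$ inherits from Chow groups the structure of an oriented theory with a right exact localization sequence.

Put $\Lambda_m=\Hom(\zz(m)[2m],\mot(W_n))$ and $\Lambda=\bigoplus_m\Lambda_m=D^*(\qq)$. Let $\Lambda'\subset\Lambda$ be the sum of the images of $\CH_*(P)$ under all maps $P\to W_n$ from products of projective spaces. Then $B'=\CH^*\otimes(\zz\oplus\Lambda')$ is a theory of the same kind, and the natural map $\psi:B'\to B$ is injective on $\proj$.

Let $G:\Omega^*\to B$ send a class to the morphism $\mot(X)\to\mot(W_n)$ defined by its component of degree $n$. On $\proj$ it takes values in $B'$. By the existence part of Theorem \ref{vishik}, this restriction extends to an operation $G':\Omega^*\to B'$. By the uniqueness part, $G=\psi G'$. Consequently each $\mot(Y_j)\to\mot(W_n)$ factors through a finite sum of motives $\zz(m)[2m]$, mapping to $\mot(W_n)$ by elements of $\Lambda'$. So $\Lambda=\Lambda'$, and $\mot(W_n)$ is a filtered colimit of such finite sums. There are no non-zero morphisms between the $\zz(m)[2m]$ with different $m$. Passing to the colimit, we find that each $\Lambda_m$ is torsion-free and that, for every compact motive $N$,
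$$\Hom(N,\mot(W_n))=\bigoplus_m\Hom(N,\zz(m)[2m])\otimes\Lambda_m.$$
It remains to show that $\Lambda_m$ is finitely generated, for then a basis of $\Lambda$ gives the decomposition.

The addition on $W_n$ makes $\Lambda$ a graded ring. As $\Omega^n(\qq)=0$, we have $\Lambda_0=\Lambda_0'=\zz$. A class in $\Omega^n(P)$ is a finite sum of terms $\pm a\,c_1(L_1)\cdots c_1(L_l)$, with $a$ in a fixed finite basis of $\laz^{n-l}$. By the K\"unneth formula, the ring $\Lambda$ is generated by the images of $\CH_*((\pp^\infty)^{\times l})$ under the maps classifying $\pm a\,z_1\cdots z_l$, where the $z_i$ are the hyperplane classes. Such a map is null on $\pp^{i_1}\times\dots\times\pp^{i_l}$ if some $i_s=0$. So in degree $m>0$ only the finitely many maps with $l\leq m$ contribute generators. Thus $\Lambda_m$ is finitely generated.
\end{proof}

\begin{proposition}\label{real}
The groups $H_i(W_n(\rr);\zz)$ are finitely generated and have no odd torsion.
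\end{proposition}

\begin{proof}
The spaces $W_n(\rr)=\colim Y_j(\rr)$ and $W_n(\cc)=\colim Y_j(\cc)$ are $H$-spaces. By Proposition \ref{motive} and (\ref{mod2}) they are connected, the integral homology of $W_n(\cc)$ is free of finite type, and the groups $H_i(W_n(\rr);\zz/2)$ are finite. In particular, the homotopy groups of $W_n(\cc)$ are finitely generated.

Put $F=\qq(\sqrt{-1})$, and let $R_j$ be the Weil restriction of $(Y_j)_F$ to $\qq$. Pull $\iota_j$ back along the evaluation $(R_j)_F\to Y_j$ and push it forward to $R_j$. The resulting class restricts to $2\iota_j$ on $Y_j\subset R_j$. On real points this inclusion is $Y_j(\rr)\subset Y_j(\cc)$. Hence the doubling map $[2]$ of $W_n(\rr)$, restricted to $Y_j(\rr)$, factors up to homotopy through $Y_j(\cc)$. A homology or homotopy class of $W_n(\rr)$ which dies in $W_n(\cc)$ does so at a finite stage, and is therefore killed by $[2]$.

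The map $[2]$ is multiplication by $2$ on homotopy groups, so it is bijective on homology with coefficients in $\zz[1/2]$. This homology thus embeds in that of $W_n(\cc)$, which excludes odd torsion.

Put $\Gamma_i=\pi_i(W_n(\rr))$. The kernel of $\Gamma_i\to\pi_i(W_n(\cc))$ is killed by $2$, so $2\Gamma_i$ is finitely generated. Suppose that $\Gamma_a$ is finitely generated for $a<i$. By Serre's theorem, the Hurewicz map $\Gamma_i\to H_i(W_n(\rr);\zz)$ has finitely generated kernel and cokernel. Its target is finite modulo $2$, so $\Gamma_i/2$ is finite and $\Gamma_i$ is finitely generated. By induction all homotopy groups, and hence all homology groups, are finitely generated.
\end{proof}

Put $W_n'=W_n$ for $n\geq2$. Let $W_1'$ be the fibre of the map $W_1\to\pp^\infty$ which represents $\Omega^1\to\CH^1$. This is an infinite loop map with the section $c_1$, so
\begin{equation}\label{W1}
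W_1\simeq\pp^\infty\times W_1'.
\end{equation}

\begin{corollary}\label{inv}
The space $W_n'$ is simply connected and $2$-effective. Its reduced motive is $\bigoplus_{m\geq2}\zz(m)[2m]^{r_m}$ with all $r_m$ finite. The groups $H_i(W_n'(\rr);\zz)$ are finitely generated and have no odd torsion.
\end{corollary}

\begin{proof}
The spectrum $\MGL$ is connective and $\MGL\to H\zz$ is an isomorphism on $\pi_0$ \cite{Ho}. This gives simple connectivity. Every map from a compact object to $W_n'$ factors through some composite $Y_j\to W_n\to W_n'$. The class of this composite has degree $\geq2$, or has degree $1$ and vanishes in $\CH^1$. So the composite factors through $Y_j/U$, where $Y_j\setminus U$ has codimension $\geq2$. Stratifying $Y_j\setminus U$ and using homotopy purity, we see that $Y_j/U$ is $2$-effective. Hence so is $W_n'$, a filtered colimit of such spaces. The other assertions pass from $W_n$ to its retract $W_n'$; summands with $m<2$ are excluded by connectivity.
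\end{proof}

\subsection{A vanishing criterion}

The spectra we shall meet are not compact, so the conservativity theorem of \cite{Ba2} does not apply directly. Proposition \ref{vanish} replaces it.

\begin{lemma}\label{witt}
Let $E$ be effective and $c$-connective, and let the homotopy module $\pi$ be a quotient of $\pi_c(E)_*$.
\begin{itemize}
\item[$(1)$] If $h\pi=0$ and $F$ is a finitely generated field, then $\pi_{j+1}(F)=\rho\,\pi_j(F)$ for $j\gg0$.
\item[$(2)$] If $\eta\pi=\pi$, then $h\pi=0$ and $2\pi=\pi$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The $2$-cohomological dimension $e$ of $F(\sqrt{-1})$ is finite. Let $F'/F$ be finite and $j\geq e$, and let $I$ denote the fundamental ideal of the Witt ring. The Milnor conjecture gives $I^{j+1}(F'(\sqrt{-1}))=0$, hence $I^{j+1}(F')=2I^j(F')$; see \cite[Sections 35 and 40]{EKM}. By \cite{Mo2}, $K_j^{MW}(F')/h=I^j(F')$, with $\rho$ acting as $\pm2$. Now apply $(b_{iii})$ and the projection formula.

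(2) We have $h\pi=h\eta\pi=0$, so $\eta\rho=-2$ on $\pi$. By (1), $\pi_j(F)=\eta\pi_{j+1}(F)=2\pi_j(F)$ for $j\gg0$. Surjectivity of $\eta$ extends this to all $j$.
\end{proof}

\begin{proposition}\label{vanish}
Let $E$ be effective and $m$-connective. Suppose that $H\zz\wedge E\simeq\bigoplus_{i>m}\zz(i)[2i]^{r_i}$ with all $r_i$ finite, and that $\pi_m(E(\rr))=0$. Then $E$ is $(m+1)$-connective.
\end{proposition}

\begin{proof}
Put $\pi=\pi_m(E)_*$, and let $\tau\subset\pi$ be the kernel of multiplication by $2$. By $(b_i)$, $\eta\pi=\pi$. So $h\pi=0$ and $2\pi=\pi$ by Lemma \ref{witt}. By $(b_{ii})$, $\pi[\rho^{-1}]=0$. Thus every section of $\pi$ is killed by a power of $\rho$, and hence by a power of $2$.

The cofibre $E/2$ is effective and $(m+1)$-connective. The module $\theta=\pi_{m+1}(E/2)_*$ is killed by $4$ and maps onto $\tau$. By $(b_i)$,
$$\theta/\eta=(K^M_{*+m+1}/2)^{r_{m+1}}.$$
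Lift the generators to sections of $\theta$ over $\qq$, and let $\theta'$ be the cokernel of the resulting map $(K^{MW}_{*+m+1})^{r_{m+1}}\to\theta$. Then $\eta\theta'=\theta'$, so $\theta'=4\theta'=0$ by Lemma \ref{witt}(2).

It follows that $\tau$ is generated over $K^{MW}_*$ by finitely many sections over $\qq$. Hence $\rho^N\tau=0$ for some $N$. Let $F$ be a finitely generated field. Lemma \ref{witt}(1), applied to the quotient $\tau$ of $\theta$, gives $\tau_j(F)=\rho^N\tau_{j-N}(F)=0$ for $j\gg0$. Since $\pi_j(F)$ is a $2$-primary torsion group, it vanishes for $j\gg0$. As $\eta$ is surjective, it vanishes for all $j$.
\end{proof}

\section{Main result}\label{sec5}

We can now state the classification.

\begin{theorem}\label{MAIN}
Let $k$ be any field of characteristic zero, $A$ a free theory, and $B$ any contravariant functor from $\hk$ to sets. Then operations $A\to B$ on $\smk$ are in bijection with natural transformations $A\to B$ on $\cell$.

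More precisely, both kinds of data extend uniquely to natural transformations on $\cat$. Every element of $A(X)$, $X\in\smk$, has the form $f^*a$ for a pure complex $K$, a map $f\in[X,K]$ and an element $a\in A(K)$. The bijection is given by $G(f^*a)=f^*G(a)$.
\end{theorem}

We deduce it from a structure theorem for the representing spaces.

\begin{theorem}\label{CELLS}
For $n\geq1$, the space $W_n$ is the colimit of a sequence $K_0\to K_1\to\cdots$ of pure complexes defined over $\qq$, where $K_0$ is a point and $K_m$ is obtained from $K_{m-1}$ by attaching finitely many $m$-cells.
\end{theorem}

\subsection{Inductive assumption}

The formation of $W_n$ commutes with the essentially smooth base change from $\qq$ to $k$ \cite[Appendix A]{Ho}. So we prove Theorem \ref{CELLS} over $\qq$. By (\ref{W1}) it suffices to treat $W=W_n'$. Let $r_m$ be as in Corollary \ref{inv}.

Let $m\geq2$. Assume that we have a pointed map $K_{m-1}\to W$, with cofibre $C$, such that:
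\begin{itemize}
\item[$(c_i)$] $K_{m-1}$ is a pure complex with one $0$-cell and all other cells of dimensions $2,\dots,m-1$;
\item[$(c_{ii})$] $\widetilde\mot(C)\simeq\bigoplus_{i\geq m}\zz(i)[2i]^{r_i}$;
\item[$(c_{iii})$] $C$ is $(m-1)$-connected.
\end{itemize}
For $m=2$ these hold with $K_1=K_0$ a point, by Corollary \ref{inv}.

By $(c_i)$, the space $K_{m-1}$ is simply connected and $2$-effective. So $C$ is $2$-effective. Let $\Phi$ be the fibre of $K_{m-1}\to W$. The relative Hurewicz theorem says that $\Phi$ is $(m-2)$-connected and $\pi_{m-1}(\Phi)=\pi_m(C)$. It follows from the classical theorem on stalks, because $\aaa^1$-localization preserves connectivity, and preserves the first non-trivial homotopy sheaf when that sheaf is strictly $\aaa^1$-invariant \cite[Chapter 6]{Mo}.

Put $E=\Sigma^\infty C$ and $\Pi=\pi_m(E)_{-m}(\qq)$. Since $\aaa^m\setminus0\simeq S^{m-1}\wedge\gm^{\wedge m}$, Morel's description of $\gm$-loops by contractions and $(b_{iv})$ give
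\begin{equation}\label{attach}
[\aaa^m\setminus0,\Phi]_{\mathrm{pointed}}=\pi_{m-1}(\Phi)_{-m}(\qq)=\pi_m(C)_{-m}(\qq)=\Pi.
\end{equation}

\subsection{Induction step}

The new cells must account for the motive and for the real homology at the same time. Write $r=r_m$ and $H=H_m(C(\rr);\zz)=\pi_m(E(\rr))$. The motive and the real realization give homomorphisms
$$\mu:\Pi\to\Hom(\zz(m)[2m],\widetilde\mot(C))=\zz^r,\qquad \lambda:\Pi\to H.$$
By (\ref{mod2}), $H/2=(\zz/2)^r$, and under this identification $\mu\equiv\lambda$ modulo $2$.

\begin{proposition}\label{choice}
There are $x_1,\dots,x_r\in\Pi$ such that the $\mu(x_i)$ form a basis of $\zz^r$ and the $\lambda(x_i)$ generate $H$.
\end{proposition}

\begin{proof}
The space $K_{m-1}(\rr)$ is a finite CW-complex of dimension $\leq m-1$. In the exact sequence
$$0\to H_m(W(\rr);\zz)\to H\to H_{m-1}(K_{m-1}(\rr);\zz)$$
the last group is therefore free of finite rank. By Corollary \ref{inv}, $H$ is finitely generated without odd torsion. As $H/2=(\zz/2)^r$, it has $r$ generators $g_1,\dots,g_r$. Their classes form a basis of $(\zz/2)^r$. This basis lifts to a basis $e_1,\dots,e_r$ of $\zz^r$, since $GL_r(\zz)\to GL_r(\zz/2)$ is onto.

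The map $\mu$ is onto by $(b_i)$. So $\lambda$ is onto modulo $2$, and its cokernel is finite of odd order. By $(b_{ii})$, any $g\in H$ is the realization of some $y\in\pi_m(E)_{j-m}(\qq)$ with $j\geq0$, and then $\lambda(\eta^jy)=\pm2^jg$. Hence $\lambda$ is onto.

Choose $x_i'$ with $\mu(x_i')=e_i$. Then $\lambda(x_i')-g_i=2\lambda(y_i)$ for some $y_i\in\Pi$. The element $x_i=x_i'+\eta\rho y_i$ has $\mu(x_i)=e_i$ and $\lambda(x_i)=g_i$.
\end{proof}

By (\ref{attach}), each $x_i$ is given by a map $\aaa^m\setminus0\to K_{m-1}$ together with a null-homotopy in $W$. Attaching the corresponding $r$ cells, we get a map $K_m\to W$. Its cofibre $C'$ is the cofibre of
$$(x_1,\dots,x_r):\bigvee_{i=1}^rS^{2m,m}\to C.$$
Thus $C'$ is $2$-effective and $(m-1)$-connected. By Proposition \ref{choice}, $\widetilde\mot(C')\simeq\bigoplus_{i>m}\zz(i)[2i]^{r_i}$ and $H_m(C'(\rr);\zz)=0$. Proposition \ref{vanish} shows that $\Sigma^\infty C'$ is $(m+1)$-connective. By $(b_{iv})$, $C'$ is $m$-connected. This proves $(c_i)$--$(c_{iii})$ for $m+1$.

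The fibre of $K_m\to W$ is $(m-1)$-connected. So $\colim K_m\to W$ is an isomorphism on all homotopy sheaves, hence an equivalence. Theorem \ref{CELLS} is proved.

\subsection{Transformations on pure complexes}

We return to an arbitrary $k$ and fix $B$. Call a contravariant functor $P$ from $\cat$ to sets \emph{good} if it has two properties. First, natural transformations $P\to B$ on $\cat$ restrict bijectively to those on $\cell$, and also to those on $\smk$. Second, every element of $P(X)$, $X\in\smk$, is pulled back from a pure complex. Theorem \ref{MAIN} says that free theories are good.

Restriction of functors commutes with colimits, so a colimit of good functors is good. The cokernel of an additive map $P_1\to P_0$ is a coequalizer of two maps of set-valued functors $P_1\oplus P_0\rightrightarrows P_0$. By Proposition \ref{pres}, it suffices to treat elementary functors. These are filtered colimits of functors
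$$P=[-,S\times W],\qquad W=W_{n_1}\times\dots\times W_{n_t},$$
with $S$ a finite set and all $n_i\geq1$. We fix such a $P$.

Taking products, let $K_j$ and $Y_j$ now denote the towers for $W$ given by Theorem \ref{CELLS} and Proposition \ref{tower}, with scalars extended to $k$. Objects of $\cat$ are compact, so on $\cat$
\begin{equation}\label{two}
P=\colim_j\,[-,S\times K_j]=\colim_j\,[-,S\times Y_j].
\end{equation}
The first equality shows that every element is pulled back from a pure complex. With the Yoneda lemma, it also identifies both the transformations on $\cat$ and those on $\cell$ with $\lim_jB(S\times K_j)$. The second equality identifies the transformations on $\cat$ with $\lim_jB(S\times Y_j)$. In particular, they are determined by their restrictions to $\smk$.

Conversely, let $G$ be a transformation on $\smk$. The transition maps of the tower $Y_j$ are morphisms of varieties. So the values of $G$ on the universal elements of $P(S\times Y_j)$ are compatible, and define a transformation $\widetilde G$ on $\cat$. We must show that $G=\widetilde G$ on $\smk$.

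\subsection{The uniqueness}

The difficulty is that $G$ is only known to commute with morphisms of varieties. On $S\times Y_i\times Y_i$, let $s$ be the projection to $S$, and let $\iota',\iota''$ be the two universal maps to $W$. Put
$$\delta_i=(s,\iota'-\iota'')\in P(S\times Y_i\times Y_i).$$

Let $\alpha\in P(X)$. To compare $G(\alpha)$ with $\widetilde G(\alpha)$, we may replace $X$ by a Jouanolou device, which is isomorphic to $X$ in $\hk$. So let $X$ be affine. It is a filtered limit of smooth affine $\qq$-varieties, and the $W$-component of $\alpha$ comes from one of them. By Propositions \ref{diff} and \ref{tower}, $\alpha$ is then the pull-back of some $\delta_i$ along a morphism of varieties. It is thus enough to prove $G(\delta_i)=\widetilde G(\delta_i)$.

By compactness there are an index $j$ and a map $\tau:Y_i^2\to Y_j^2$ in $\hk$ with
$$\tau^*(\iota',\iota'')=(\iota'-\iota'',\iota'').$$
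Sums of finite classes are finite. So Proposition \ref{tower} gives an index $l\geq i$ and a \emph{morphism of varieties} $\sigma:Y_j^2\to Y_l^2$ with
$$\sigma^*(\iota',\iota'')=(\iota'+\iota'',\iota'').$$
The composite $\sigma\tau$ and the transition morphism $p:Y_i^2\to Y_l^2$ induce the same map to $W\times W$. After increasing $l$, they are equal in $\hk$. Multiply all these maps by the identity of $S$. Since $G$ commutes with $p^*$ and $\sigma^*$, and $B$ is a functor on $\hk$, we get
$$G(\delta_i)=p^*G(\delta_l)=\tau^*\sigma^*G(\delta_l)=\tau^*G(s,\iota').$$
The same equalities hold for $\widetilde G$. The element $(s,\iota')$ is pulled back along a projection from the universal element on $S\times Y_j$, where $G$ and $\widetilde G$ agree. Hence $G(\delta_i)=\widetilde G(\delta_i)$. So $P$ is good, and Theorem \ref{MAIN} is proved. \qed

\begin{remark}
The hypothesis on the source cannot be dropped. Let $A=E^{2*,*}$ for an $\MGL$-module $E$. By (\ref{split}), the map $\Omega^*\otimes_\laz A(k)\to A$ is an isomorphism on $\cell$. If the conclusion of Theorem \ref{MAIN} holds for $A$ and all $B$, then the inverse isomorphism extends to $\cat$. Hence $A$ is free on $\cat$.
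\end{remark}

\section{Lifting operations}\label{sec6}

Throughout this section $A$ is a free theory. Theorem \ref{MAIN} has the following immediate consequence.

\begin{corollary}\label{compare}
Let $B\to B'$ be a morphism of contravariant functors on $\hk$ which is bijective on pure complexes. Then every operation $A\to B'$ lifts uniquely to an operation $A\to B$.
\end{corollary}

For oriented targets this brings us back to projective spaces. No right exact localization sequence is needed, so the next result covers motivic cohomology and algebraic K-theory in all degrees.

\begin{theorem}\label{large}
Let $A^*$ be as in Theorem \ref{vishik}, and let $E$ be an $\MGL$-module. Then operations $A^*\to E^{*,*}$ on $\smk$ are in bijection with transformations on $\proj$.
\end{theorem}

\begin{proof}
Put $M=E^{*,*}(k)$, graded by weight. By (\ref{split}), the map $\Omega^*\otimes_\laz M\to E^{*,*}$ is bijective on pure complexes. By Corollary \ref{compare} we may replace the target with $\Omega^*\otimes_\laz M$. This functor is a retract of $\Omega^*\otimes_\laz(\laz\oplus M)$, where $M^2=0$, and Theorem \ref{vishik} applies to the latter.
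\end{proof}

We turn to two non-oriented targets. Let $\mathbf I^q$ be the sheaf of $q$-th powers of the fundamental ideal of the Witt ring, equal to the Witt sheaf for $q\leq0$.

\begin{theorem}\label{lift}
\begin{itemize}
\item[$(1)$] Let $k=\cc$. Every operation $A(X)\to KO^{2q}(X(\cc))$ lifts uniquely to an operation $A(X)\to GW^q(X)$.
\item[$(2)$] Let $k=\rr$ and $q\geq0$. Every operation $A(X)\to H^q(X(\rr);\zz)$ lifts uniquely, along the real cycle class map, to an operation $A(X)\to H^q(X,\mathbf I^q)$.
\end{itemize}
\end{theorem}

\begin{proof}
Both comparison maps belong to morphisms of cohomology theories on motivic spaces. Suppose that, on the reduced cohomology of each sphere $S^{2m,m}$, such a morphism is bijective in the degree considered, surjective one degree lower and injective one degree higher. This means that two adjacent relative groups vanish on the spheres. The vanishing passes to all pure complexes by induction on the cells, so Corollary \ref{compare} applies.

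In case (1) the condition on spheres is proved by M.~Zibrowius, see \cite[Theorem 2.6]{Zi} and its proof. In case (2), by J.~Jacobson \cite{Ja}, $H^*(X(\rr);\zz)$ is the colimit of the groups $H^*(X,\mathbf I^j)$, $j\geq q$, along multiplication by $2$. The group $\widetilde H^a(S^{2m,m},\mathbf I^j)$ is $I^{j-m}(\rr)$ for $a=m$, and is zero otherwise. The map $2:I^t(\rr)\to I^{t+1}(\rr)$ is always injective, and is bijective for $t\geq0$. So on spheres the comparison map is bijective for $a\leq q$ and injective for $a=q+1$.
\end{proof}

For example, compose the realization $\Omega^n(X)\to MU^{2n}(X(\cc))$ with any unstable topological operation $MU^{2n}\to KO^{2q}$. By (1), the composite has a unique algebraic refinement $\Omega^n\to GW^q$. Over $\rr$, restrict the complex cycle class of a codimension $n$ cycle to the real points. By (2), this is the real cycle class of a unique operation
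$$\CH^n(X)\to H^{2n}(X,\mathbf I^{2n}).$$
This operation is additive, by the uniqueness of lifts for the source $\CH^n\times\CH^n$.

\end{document}
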